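\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{Cor}[theorem]{Corollary}
\newtheorem{Problem}{Problem}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\e}{\varepsilon}
\newcommand{\M}{\mathcal{M}}
\newcommand{\G}{\mathcal{G}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\area}{area}

\begin{document}
\title{Hearing the shape of typical convex surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a typical closed convex surface in $\R^3$, in the sense of Baire category, is determined up to congruence by its Laplace--Beltrami spectrum among all convex surfaces. No symmetry or regularity is assumed. The main analytic step shows that a convex surface with the spectrum of a sufficiently blunt polyhedron is itself a polyhedron.
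\end{abstract}

Kac \cite{Kac} asked whether the eigenvalues of the Laplacian determine a shape. In general they do not. Vign\'eras \cite{V} found counterexamples among closed hyperbolic surfaces, and Gordon, Webb and Wolpert \cite{GWW} among plane domains. Wolpert \cite{W} showed, however, that the answer is positive for generic hyperbolic surfaces. For closed convex surfaces, the uniqueness theorems known to us concern special families, notably the surfaces of revolution of Br\"uning and Heintze \cite{BH} and of Zelditch \cite{Z}. (See \cite{Zs} for a survey.)

We settle the generic form of Kac's problem in the space of all convex surfaces, with the Hausdorff metric.

\begin{theorem}\label{main}
For a typical convex surface $K\subset\R^3$, every convex surface with the same Laplace--Beltrami spectrum as $K$ is congruent to $K$.
\end{theorem}

The difficulty is that the curvature of the competing surface is only a measure, so the usual heat and wave trace expansions do not apply to it. The next theorem removes this difficulty for a dense set of spectra. If the conical points of $S$ have total angles $2\pi(1-x_i)$, put
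\[
\kappa(S)=\sum_i f(x_i),\qquad f(x)=\frac{x^2}{12(1-x)} .
\]

\begin{theorem}\label{poly}
There is an absolute constant $\kappa_0>0$ such that every convex surface isospectral to a convex polyhedron $P$ with $\kappa(P)<\kappa_0$ is a polyhedron.
\end{theorem}

Section 2 defines a trace remainder, and Section 3 computes how it reacts when curvature is added to a polyhedron. In Section 4 we show that the remainder detects pairs of nearby points carrying curvature, and deduce Theorem \ref{poly}. In Section 5 we cut off the tips of a polyhedron, which makes its angles audible. Section 6 combines this with a semicontinuity argument to prove Theorem \ref{main}.

\section{Preliminaries}

A \emph{convex surface} is the boundary of a convex body in $\R^3$, with its inner metric $d$ and area measure $A$. We also admit doubly covered plane convex bodies. With the Hausdorff metric, convex surfaces form a locally compact space, hence a Baire space, in which the doubly covered ones are nowhere dense. A property is \emph{typical} if it fails only on a countable union of nowhere dense sets.

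\begin{theorem}[Klee \cite{K}]\label{klee}
A typical convex surface is of class $C^1$.
\end{theorem}

\begin{theorem}[Fort \cite{F}]\label{fort}
An upper semicontinuous map from a Baire space to the nonempty compact subsets of a metric space is lower semicontinuous at typical points.
\end{theorem}

We divide the curvature measure by $2\pi$ and call the result $\mu$. It has mass $2$, and an atom of mass $x<1$ is a conical point of angle $2\pi(1-x)$. The surface is a \emph{polyhedron} exactly when $\mu$ has finite support. Its atoms are then the \emph{vertices}. We use the following classical facts.

\begin{itemize}
\item[(a)] Every metric of nonnegative curvature on the sphere is realized by a convex surface, which is unique up to congruence \cite{A,P}.
\item[(b)] Hausdorff convergence of convex surfaces implies Gromov--Hausdorff convergence and weak convergence of $A$ and $\mu$ \cite{A}. It also implies convergence of each eigenvalue \cite{Sh}. By (a) and Blaschke's selection theorem, Gromov--Hausdorff convergence to a convex surface implies Hausdorff convergence up to congruences.
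\item[(c)] The first positive eigenvalue is at most $C/\mathrm{diam}^2$ (\cite{Ch} and approximation). A ball of radius $s\le\mathrm{diam}$ has area between $s^2\area/\mathrm{diam}^2$ and $\pi s^2$.
\item[(d)] Up to scale, convex surfaces are isometric precisely to the spaces
\[
(\Sp,e^{2u_\mu}g_{\rm round}),\qquad u_\mu(z)=-\int\log|z-w|\,d\mu(w),
\]
where $\mu\geq0$ has mass $2$ and atoms smaller than $1$, and $|z-w|$ is chordal distance. The curvature is $\mu$. The distance $d_\mu$ converges uniformly when $\mu$ converges weakly within this class, and the same holds locally in plane coordinates \cite{R}.
\end{itemize}

In these coordinates the Laplacian $\Delta\ge0$ is the operator of the form $\int|\nabla v|^2$ on $H^1(\Sp)$, taken in $L^2$ with density $\varrho=e^{2u_\mu}$. For a polyhedron this is the Friedrichs extension. Waves propagate with speed at most one with respect to $d_\mu$. All our integrability bounds come from Jensen's inequality: for a measure $m$ of mass $x$,
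\begin{equation}\label{jensen}
\exp\Big(-q\int\log|z-w|\,dm(w)\Big)\le\frac1x\int|z-w|^{-qx}\,dm(w).
\end{equation}

The closest earlier uniqueness results are the following two.

\begin{theorem}[Wolpert \cite{W}]
Outside a proper real analytic subset of Teichm\"uller space, a closed hyperbolic surface is determined by its spectrum among hyperbolic surfaces.
\end{theorem}

\begin{theorem}[Zelditch \cite{Z}]
Within the class of real analytic convex surfaces of revolution satisfying a generic nondegeneracy condition on closed geodesics, isospectral surfaces are isometric.
\end{theorem}

The unknown is a finite list of numbers in the first case, and an analytic function of one variable in the second. For general smooth surfaces, isospectral sets are known to be compact \cite{OPS}. Corners and isolated conical points can be distinguished from smoothness by heat coefficients \cite{LR,Su}, provided the competitor is smooth away from finitely many points. These results leave open the question answered by Theorem \ref{main}:

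\begin{Problem}
Are typical convex surfaces determined by their spectrum among all convex surfaces?
\end{Problem}

We do not decide whether \emph{every} convex surface is so determined.

\section{Traces and Cones}

A \emph{profile of range $r$} is a smooth even function $k$ supported in $[-2r,2r]$. Define $F$ by letting $F(|\xi|^2)$ be the Fourier transform of $k(|\cdot|)$ on $\R^2$. In the plane, $F(\Delta)$ has kernel $k(|y-y'|)$, and $F(0)=\int_{\R^2}k$. Since $F(\Delta)$ is a superposition of the operators $\cos(t\sqrt\Delta)$ with $|t|\le2r$, on any surface the value $F(\Delta)(y,y)$ depends only on the ball $B(y,r)$.

On the cone of angle $2\pi\beta$, where $\beta=1-x$, write $F(\Delta)(y,y)=k(0)+\Theta_x(s)$, with $s$ the distance from $y$ to the apex. The function $\Theta_x$ has compact support, and
\begin{equation}\label{coneint}
\int_{\rm cone}\Theta_x=\frac{F(0)}{12}\Big(\frac1\beta-\beta\Big)=F(0)\Big(\frac x6+f(x)\Big).
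\end{equation}
For $x<1/2$, Carslaw's formula gives
\begin{equation}\label{carslaw}
\Theta_x(s)=\int_\R D_x(w)\,k\big(2s\cosh\tfrac w2\big)\,dw,\qquad
D_x(w)=\frac{-\sin(\pi/\beta)}{2\pi\beta\,\big(\cosh(w/\beta)-\cos(\pi/\beta)\big)} .
\end{equation}
Both formulas are classical for the heat kernel (see \cite{Ko}), and they pass to $F$ by uniqueness of the Laplace transform.

For $0\le x\le1/4$, the quotient $D_x(w)/x$ is smooth and positive, and it and all its $x$-derivatives are $O(e^{-3|w|/4})$. For these $x$ put
\[
N_x(s)=2\pi\int_s^\infty t\,\Theta_x(t)\,dt,\qquad \dot N=\partial_xN_x\big|_{x=0}.
\]
The functions $\Theta_x$, $N_x$, $\dot N$ vanish for $s\ge r$, and they are nonnegative if $k$ is. By \eqref{coneint},
\begin{equation}\label{Nzero}
N_x(0)=F(0)f'(x),\qquad \dot N(0)=F(0)/6 .
\end{equation}

For a convex surface $S$ define
\[
T_k(S)=\Tr F(\Delta)-k(0)\area(S)-\tfrac13F(0),\qquad R_k(S)=T_k(S)-F(0)\kappa(S).
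\]
We call $R_k$ the \emph{remainder}. We shall compare it with the mass of \emph{close pairs},
\[
E(r)=(\mu\times\mu)\{(p,p'):0<d(p,p')\le r\}.
\]
Always $E(r)\to0$ as $r\to0$. Moreover, $S$ is a polyhedron if and only if $E(r)=0$ for some $r>0$.

\section{Lemmata on moving curvature}

\begin{lemma}\label{smooth}
Let $F$ be a Schwartz function on $[0,\infty)$.
\begin{enumerate}
\item Let $U$ be a plane disc, $q>1$, and $\Delta_\varrho$ the Dirichlet Laplacian with density $\varrho\in L^q(U)$. The kernels of $F(\Delta_\varrho)$ and $\Delta_\varrho^{-1}F(\Delta_\varrho)$ are smooth functions of $\varrho$ with values in $C(\overline U\times\overline U)$. Their derivatives are bounded on bounded sets.
\item On $\Sp$, the trace $\Tr F(\Delta_\varrho)$ is a smooth function of $\varrho\in L^2$. If $\|\varrho\|_2$ and $1/\int\varrho$ are bounded, its first three derivatives are bounded by a constant times a fixed Schwartz seminorm of $F$.
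\end{enumerate}
\end{lemma}

\begin{proof}
Give $H^1_0(U)$ the Dirichlet inner product and define $X$ by $\langle Xv,v'\rangle=\int vv'\varrho$. This bounded operator depends linearly and continuously on $\varrho$, and its eigenvalues are $1/\lambda_j$. With $G$ the Green function of $U$, set
\[
g_p=\int G(\cdot,w)G(w,p)\varrho(w)\,dw\in H^1_0(U).
\]
This is bounded linear in $\varrho$ and continuous in $p$. If the $e_j$ are the $L^2(\varrho)$-normalized eigenfunctions, then $\langle g_p,\lambda_j^{-1/2}e_j\rangle=\lambda_j^{-3/2}e_j(p)$. Hence
\[
F(\Delta_\varrho)(p,p')=\langle\Phi(X)g_p,g_{p'}\rangle,\qquad \Phi(a)=a^{-3}F(1/a).
\]
Extend $\Phi$ by zero to $a\le0$ and cut it off beyond the bound for $\|X\|$. It is then smooth with compact support. By Fourier inversion and Duhamel's formula, the $n$th derivative of $X\mapsto\Phi(X)$ has norm at most $C\int|t|^n|\widehat\Phi(t)|\,dt$. The same argument applies to $F(\lambda)/\lambda$.

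On the sphere, use $H^1$ modulo constants and $\langle Xv,v'\rangle=\int vv'\varrho-\int v\varrho\int v'\varrho/\int\varrho$. As $\iint G^2|\varrho|\otimes|\varrho|\le C\|\varrho\|_2^2$, the operator $X$ depends smoothly on $\varrho$ in Hilbert--Schmidt norm. Now write $\Tr F(\Delta_\varrho)=F(0)+\Tr(X\Phi(X)X)$ with $\Phi(a)=a^{-2}F(1/a)$.
\end{proof}

Let $\M(\e,\delta)$ be the convex set of measures of mass $2$ on $\Sp$ that give mass at most $\e$ to each disc of radius $\delta$. We identify a measure with its surface in (d). On $\M(1/8,\delta)$, inequality \eqref{jensen} bounds $\varrho$ in $L^4$ and gives
\begin{equation}\label{holder}
\tfrac14|z-w|\le d_\mu(z,w)\le C|z-w|^{1/2}.
\end{equation}
The derivatives of $\varrho$ in the directions of signed measures $\sigma_i$ are $2^n\varrho\,u_{\sigma_1}\cdots u_{\sigma_n}$. Every $L^q$ norm of $u_\sigma$, $q<\infty$, is bounded by a multiple of the total variation $|\sigma|$. Thus Lemma \ref{smooth} gives smooth dependence on $\mu$ \emph{in total variation}. Derivatives commute with integration over point masses, because $w\mapsto\log|\cdot-w|$ is continuous in $L^q$.

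\begin{lemma}\label{dist}
For $\mu,\mu'\in\M(1/8,\delta)$ we have $|d_\mu-d_{\mu'}|\le C(\delta)|\mu-\mu'|^{1/5}$.
\end{lemma}

\begin{proof}
By mollification and (d), assume both measures smooth. The function $\phi=|e^{u_{\mu'}-u_\mu}-1|$ satisfies $\int\phi\,dA_\mu\le C|\mu-\mu'|$. Fix $p,q$. The segment inequality \cite[Theorem 2.11]{CC} gives a $d_\mu$-shortest path from $B(p,s)$ to $B(q,s)$ along which $\int\phi\le Cs^{-2}|\mu-\mu'|$. With \eqref{holder},
\[
d_{\mu'}(p,q)\le d_\mu(p,q)+Cs^{1/2}+Cs^{-2}|\mu-\mu'|.
\]
Take $s=|\mu-\mu'|^{2/5}$ and use symmetry.
\end{proof}

Call a polyhedron \emph{$r$-separated} if its vertices have mutual distances greater than $r$.

\begin{lemma}\label{add}
Let $\mu=\sum x_a\delta_{p_a}\in\M(1/8,\delta)$ be $r$-separated, with $r\le r_0(\delta)$. For every profile of range $r$ and every point $y$ that is not a vertex,
\[
F(\Delta)(y,y)=k(0)+\sum_a\Theta_{x_a}(d(p_a,y)).
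\]
Each $B(p_a,r)$ is a ball about the apex of a cone, and $R_k(\mu)=0$.
\end{lemma}

\begin{proof}
Choose $r'\in(r,2r)$ smaller than all distances between vertices. By \eqref{holder}, a simple loop of length at most $4r$ bounds a disc of curvature at most $\pi/4$. By Gauss--Bonnet, it is not a geodesic loop.

Unfold the ball about $y$ into the plane, letting its radius grow to $r'$. Each vertex $p$ that is reached opens a closed wedge $W_p$ with apex $p$. Its axis points away from $y$, its angle is $2\pi\mu\{p\}\le\pi/4$, and its two sides are glued on the surface. For two such vertices we claim
\begin{equation}\label{wedge}
|y-c|+|c-w|+|w-y|>2r'\qquad(c\in W_p,\ w\in W_{p'}).
\end{equation}
By hinge comparison $|p-p'|\ge d(p,p')>r'$. So $pp'$ is the longest side of the plane triangle $ypp'$, and the angles at $p$ and $p'$ are acute. The left side of \eqref{wedge} is convex in $(c,w)$. At $(p,p')$, its derivative in a unit direction into either wedge is at least $\cos\frac\pi8-\sin\frac\pi8>0$. Its minimum is therefore the perimeter of $ypp'$, which is at least $2|p-p'|$. This proves \eqref{wedge}.

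Taking $c=w$ shows that the wedges do not meet within radius $r'$. The growing ball cannot touch itself elsewhere, since a first contact would give a simple geodesic loop. Thus $B(y,r')$ is a disc with disjoint wedges removed and their sides glued. The same argument, started at $p_a$, shows that $B(p_a,r')$ is conical.

Fix smooth initial data supported in $B(y,\eta)$, with $\eta$ small. Let $v_0$ be the resulting wave in the plane, and $v_p$ the wave in the cone obtained by removing only $W_p$. By finite propagation speed, $v_p-v_0$ vanishes at $(t,w)$ unless
\[
t\ge\min_{c\in W_p}\big(|y-c|+|c-w|\big)-\eta .
\]
Consider the backward light cone $t+d(y,w)<2r+\eta$. By \eqref{wedge}, within this cone $v_p-v_0$ vanishes near all the other wedges. Hence $v_0+\sum_p(v_p-v_0)$ is a finite energy solution on the surface there, and by uniqueness it is the true wave. Evaluating at $y$ gives the formula. Finally, integrate it and use \eqref{coneint} and $\sum x_a=2$.
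\end{proof}

\begin{lemma}\label{deriv}
Under the assumptions of Lemma \ref{add}, fix a vertex $p_0$ and put $\sigma_w=\delta_w-\delta_{p_0}$. Then
\begin{equation}\label{first}
T_k'(\mu)[\sigma_w]=\sum_aN_{x_a}(d(p_a,w))-F(0)f'(x_0).
\end{equation}
If $w$ and $w'$ have distance greater than $r$ from all vertices, then
\begin{equation}\label{second}
T_k''(\mu)[\sigma_w,\sigma_{w'}]=\dot N(d(w,w'))+F(0)f''(x_0).
\end{equation}
\end{lemma}

\begin{proof}
Let $\sigma$ have total mass zero. The variation of $\Tr F(\Delta)$ in the direction $\sigma$ is $\int u_\sigma F^*(\Delta)(y,y)\,dA$, where $F^*=-2\lambda F'$. By scaling, $F^*$ belongs to the profile $2k+sk'$, whose cone function is $2\Theta_x+s\Theta_x'=\Delta N_x/2\pi$. Apply Lemma \ref{add} to this profile. The term $2k(0)$ cancels the variation of the area. Since $\Delta u_\sigma=2\pi\sigma$,
\[
T_k'(\mu)[\sigma]=\frac1{2\pi}\sum_a\int u_\sigma\,\Delta N_{x_a}(d(p_a,\cdot))\,dA=\sum_a\int N_{x_a}(d(p_a,\cdot))\,d\sigma .
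\]
With \eqref{Nzero}, this is \eqref{first}.

For small $t>0$, the polyhedron $\mu_t=\mu+t\sigma_w$ is still $r$-separated, and the same computation applies to it. It gives $T_k'(\mu_t)[\sigma_{w'}]=N_t(d_{\mu_t}(w,w'))-F(0)f'(x_0-t)$. Differentiate at $t=0$, using $N_0=0$ and the continuity of the distance.
\end{proof}

\section{Close pairs and polyhedra}

Suppose that the remainder vanishes for all profiles of small range. We first show that $E$ then either vanishes near zero or is bounded below by a fixed power of $r$. Afterwards we exclude the second possibility.

\begin{lemma}\label{sharp}
There is an absolute constant $C_0$ with the following property. Let $\mu\in\M(1/16,\delta)$, let $r\le r_0(\delta)$, and suppose that $R_k(\mu)=0$ for all profiles of range $r$. Then
\[
E(r-h)\le h^{-C_0}E(r+h)^{5/4}\qquad(0<h\le r/2).
\]
\end{lemma}

\begin{proof}
Put $\mathsf e=E(r+h)$. In this proof $O^*(t)$ denotes a quantity bounded by $h^{-C}t$, with $C$ absolute. Constants depending on $\delta$ are absorbed by taking $r_0$ small. We may assume $0<\mathsf e\le h^{C_1}$ for a large absolute constant $C_1$, as otherwise the claim follows from $E(r-h)\le\mathsf e$.

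Choose a profile $0\le k\le1$ of range $r$, equal to $1$ on $[0,2r-h/2]$, with $|k^{(j)}|\le C_jh^{-j}$. By Lemma \ref{smooth}, the first three derivatives of $T=T_k$ on $\M(1/8,\delta)$ are $O^*(1)$. Restricting the integral \eqref{carslaw} to $|w|\le h$ gives $\Theta_x\ge cxh$ on $[0,r-h/2]$. Hence
\begin{equation}\label{lower}
N_x\ge cxh^3\quad\text{and}\quad\dot N\ge ch^3\qquad\text{on }[0,r-3h/4].
\end{equation}

\emph{Two separated polyhedra.} Let $\theta\ge\mathsf e^{1/2}$, and delete from $\mu$ all atoms larger than $\theta$. The remaining mass $m$ in a set of diameter at most $r$ satisfies $m^2\le\mathsf e+\theta m$, so $m\le2\theta$. The surface is covered by $O^*(1)$ such sets. Thus the total remaining mass is $O^*(\theta)$. In particular, a largest atom $p_0$ has mass $x_0\ge h^{C}>\mathsf e^{1/4}$.

Let $\nu$ and $\nu_1$ be the remaining measures for $\theta=\mathsf e^{1/2}$ and $\theta=\mathsf e^{1/4}$. Move their masses to $p_0$:
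\[
\mu_0=\mu-\nu+|\nu|\delta_{p_0},\qquad \mu_1=\mu-\nu_1+|\nu_1|\delta_{p_0}.
\]
Both measures lie in $\M(1/8,\delta)$. By Lemma \ref{dist}, their distances $d_0,d_1$ differ from $d_\mu$ by less than $h/4$. Two atoms of $\mu$ larger than $\mathsf e^{1/2}$ are more than $r+h$ apart. So $\mu_0$ and $\mu_1$ are $r$-separated.

Let $V$ be the set of points at $d_\mu$-distance greater than $r+h$ from all vertices of $\mu_1$. The definition of $\mathsf e$ gives $\nu(V^c)\le\mathsf e^{3/4}$.

\emph{Expansion.} Expand $T$ about $\mu_0$ in the direction $\mu-\mu_0=\int\sigma_w\,d\nu(w)$. The third order error is $O^*(\mathsf e^{3/2})$. In the second order term, replace the base point $\mu_0$ by $\mu_1$, and replace $\nu$ by $\nu|_V$. Each change costs $O^*(\mathsf e^{5/4})$. Write $\mu_0=\sum\tilde x_a\delta_{p_a}$. Lemmas \ref{add} and \ref{deriv} give
\begin{align*}
T(\mu)={}&F(0)\Big[\sum_af(\tilde x_a)-|\nu|f'(\tilde x_0)+\tfrac12|\nu|^2f''(\tilde x_0)\Big]\\
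&+\sum_a\int N_{\tilde x_a}(d_0(p_a,w))\,d\nu(w)+\frac12\iint_{V\times V}\dot N(d_1)\,d\nu\,d\nu+O^*(\mathsf e^{5/4}).
\end{align*}
Since $\tilde x_0=x_0+|\nu|$, the bracket is the contribution to $\kappa(\mu)$ of the atoms larger than $\mathsf e^{1/2}$, up to $O^*(\mathsf e^{3/2})$. By \eqref{Nzero}, the diagonal of the double integral contributes $F(0)\sum_{w\in V}\nu\{w\}^2/12$. Up to $O^*(\mathsf e^{3/2})$, this is $F(0)$ times the contribution of the other atoms. Therefore
\[
0=R_k(\mu)=\sum_a\int N_{\tilde x_a}(d_0(p_a,w))\,d\nu(w)+\frac12\iint_{V\times V,\ w\ne w'}\dot N(d_1)\,d\nu\,d\nu+O^*(\mathsf e^{5/4}).
\]
Both integrands are nonnegative. Every pair counted by $E(r-h)$ involves $\nu$, and the $\nu\times\nu$-mass outside $V\times V$ is $O^*(\mathsf e^{5/4})$. Now \eqref{lower} gives $E(r-h)=O^*(\mathsf e^{5/4})$.
\end{proof}

\begin{Cor}\label{dicho}
Suppose that $\mu\in\M(1/16,\delta)$ has zero remainder for all profiles of sufficiently small range. Then either $\mu$ is a polyhedron, or $E(t)\ge t^{9C_0}$ for all small $t$.
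\end{Cor}

\begin{proof}
We use De Giorgi's iteration. Suppose $E(t)\le(t/8)^{8C_0}$ for some sufficiently small $t$. Put $t_j=t(1+2^{-j})/2$ and $h_j=2^{-j-3}t$. If $E(t_j)\le h_j^{8C_0}$, then Lemma \ref{sharp} gives $E(t_{j+1})\le h_j^{9C_0}\le h_{j+1}^{8C_0}$. Hence $E(t/2)=0$.
\end{proof}

The next estimates must not lose powers of $r$, so we localize. Fix, once and for all, a profile $k$ of range $1$ that is positive on $(-2,2)$ and has $F(0)=1$. Put $k_r(s)=r^{-2}k(s/r)$. Then $R_{k_r}(S)$ is the remainder $R_k$ of the surface $S$ magnified by $1/r$. We now write the remainder as the integral of a local density that vanishes on cones.

Let $\Gamma$ be the kernel of $(1-F(\Delta))/\Delta$. By the Paley--Wiener theorem and finite propagation speed, $\Gamma(p,\cdot)$ is supported in $\overline B(p,2)$ and depends only on that ball. In the plane it is the radial function
\[
\gamma(s)=\int_s^2\frac1{2\pi t}\Big(1-\int_{|z|<t}k\Big)dt,
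\]
which decreases strictly from $\infty$ to $0$ on $(0,2)$. If $p$ is the apex of a cone, it is $\gamma/\beta$.

For $0\le x\le1/4$, define $b_x$ by $b_x(\gamma(s)/\beta)=\Theta_x(s)/x$, and put $b_x(g)=0$ for $g\le0$. Then $b_x(g)\geq 0$ is smooth in $(x,g)$, and all its derivatives are bounded and have limits as $g\to\infty$. Indeed, it vanishes for $g\le\gamma(1)$. Also $\gamma(s)+\frac1{2\pi}\log s$ is smooth at $0$, and \eqref{carslaw} gives $(s\partial_s)^j\partial_x^i(\Theta_x/x)=O(s)$ for $j\ge1$. Note that $b_x(\infty)>0$. Set
\[
Z_x(p,y)=\Big(\frac16+\frac{f(x)}x\Big)\frac{b_x(\Gamma(p,y))}{\int b_x(\Gamma(p,\cdot))\,dA},\qquad
\Psi(y)=F(\Delta)(y,y)-k(0)-\int Z_{\mu\{p\}}(p,y)\,d\mu(p).
\]
The value $\Psi(y)$ depends only on $B(y,4)$. If all atoms are at most $1/4$, then
\begin{equation}\label{psi}
\int\Psi\,dA=R_k .
\end{equation}
On a cone with $x\le1/4$ we have $\Psi\equiv0$, by \eqref{coneint}.

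We use the following chart at a point $y$ of the magnified surface. Take a stereographic coordinate centred at $y$, and divide it by a number $\lambda$ chosen so that the logarithmic conformal factor has mean zero on $|z|=40$. Such a $\lambda\le Cr$ exists by continuity. The mean tends to $-\infty$ as $\lambda\to0$, because atoms are smaller than $1$. It is positive for $\lambda=Cr$, because $u_\mu$ is bounded below. The metric is then $e^{2u}|dz|^2$, with
\begin{equation}\label{chart}
u(z)=-\int\log\frac{|z-w|}{\max(|w|,40)}\,d\mu(w)=H(z)-\int\log\frac{|z-w|}{40}\,dm(w).
\end{equation}
Here $m$ is the restriction of $\mu$ to $\{|w|<40\}$, and $H$ is harmonic on that disc. On $U=\{|z|<20\}$ we have $|H|\le40\int_{|w|\ge40}|w|^{-1}d\mu$. Call the chart \emph{$\e$-good} if $|m|\le\e$ and $|H|\le2\e$ on $U$. If $\mu\in\M(\e,\delta)$ and $r\le r_0(\e,\delta)$, then all charts are $\e$-good.

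\begin{lemma}\label{local}
There is a continuous function $Q(p,p')$, invariant under $O(2)$ and zero unless $|p|,|p'|\le8$, such that in every $\e$-good chart with $\e$ small,
\[
\Psi(y)=\iint_{p\ne p'}\big(Q(p,p')+O(\e)\big)\,dm(p)\,dm(p').
\]
The function $Q$ and the implied constant depend only on $k$.
\end{lemma}

\begin{proof}
Since $u\ge-C\e$ on $U$, the ball $B(y,4)$ lies in $\{|z|<5\}$. So we may compute with the Dirichlet Laplacian of $U$. There $\Gamma$ is the Green function, which is independent of $(m,H)$, minus the kernel of $\Delta^{-1}F(\Delta)$. By Lemma \ref{smooth}, both $F(\Delta)(0,0)$ and $Z_x(p,0)$ are smooth in $(x,m,H)$. Their derivatives are bounded and continuous in $p$.

Suppose first that the restriction of $m$ to $\{|w|<8\}$ is a single atom $x\delta_p$, or zero. The rest of $u$ is the real part of a holomorphic function $\phi$, which is $O(\e)$ on compact subsets of that disc. The equation
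\[
\zeta^{1-x}=(1-x)\int_p^z(t-p)^{-x}e^{\phi(t)}\,dt
\]
defines a coordinate $\zeta$ close to $z-p$ in which the metric is that of a cone. (If $|p|>6$, include the atom in $\phi$ and use a flat coordinate.) So $B(y,4)$ is a ball in a cone, and $\Psi(y)=0$.

In general, fix $H$ and write
\[
\Psi(y)=\Psi_1(m)-\sum_pm\{p\}^2\,Y(m\{p\},p,m).
\]
Here $\Psi_1=F(\Delta)(0,0)-k(0)-\int Z_0(p,0)\,dm(p)$ and $Y=(Z_x-Z_0)(p,0)/x$ are smooth. Put $Q_H(p,p')=\frac12\Psi_1''(0)[\delta_p,\delta_{p'}]$. Since $\Psi(y)=0$ for single atoms,
\[
\Psi_1(0)=0,\qquad\Psi_1'(0)=0,\qquad Q_H(p,p)=Y(0,p,0).
\]

Write $m=x\delta_{p_0}+\nu$, where $x$ is the largest atom, possibly zero. The function $(x,\nu)\mapsto\Psi_1(m)-x^2Y(x,p_0,m)$ is smooth and vanishes for $\nu=0$. So does its quadratic Taylor polynomial, and their difference is therefore $O(|m|^2|\nu|)$. The terms belonging to the atoms of $\nu$ add up to $\sum\nu\{p\}^2Q_H(p,p)+O(|m||\nu|^2)$. Thus
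\[
\Psi(y)=\iint_{p\ne p'}Q_H\,dm\,dm+O(|m|^2|\nu|).
\]
As $\sum m\{p\}^2\le x|m|$, we have $|m||\nu|\le(m\times m)\{p\ne p'\}$. Also $Q_H=Q_0+O(\e)$. Take $Q=Q_0$. Its invariance is clear from the construction. Its support property follows from the single atom case, applied to $m=t(\delta_p+\delta_{p'})$ with $|p'|>8$ and $t\to0$.
\end{proof}

The next lemma extends the constant term known for polyhedra \cite{Ko} to all convex surfaces.

\begin{lemma}\label{const}
For every convex surface, $R_{k_r}\to0$ as $r\to0$. Consequently the area, $\kappa$, and all remainders are determined by the spectrum.
\end{lemma}

\begin{proof}
Fix $\e$ so small that Lemma \ref{local} applies and that all atoms are less than $1-2\e$. Let $p_1,\dots,p_n$ be the atoms with masses $x_i\ge\e/4$. Omit them from the integral defining $\Psi$. On the magnified surface, \eqref{psi} becomes
\[
\int\Psi\,dA=R_{k_r}+\sum_i\big(x_i/6+f(x_i)\big).
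\]
By \eqref{jensen} and \eqref{chart}, points with bounded coordinate have bounded distance from the centre of the chart. So for a large fixed $\Lambda$ and small $r$, the chart at every $y\notin\bigcup B(p_i,\Lambda)$ is $\e$-good. By Lemma \ref{local}, Fubini's theorem and (c), these points contribute $O(E(Cr))$, which tends to $0$.

In the chart at $p_i$, the density converges in $L^q_{\rm loc}$, for some $q>1$, to that of the cone of curvature $x_i$. The distances converge locally uniformly. By Lemma \ref{smooth} and \eqref{coneint}, the integral of $F(\Delta)(y,y)-k(0)$ over $B(p_i,\Lambda)$ tends to $x_i/6+f(x_i)$. The integral of the $Z$-term over this ball is at most $C\mu(B(p_i,\Lambda+2)\setminus\{p_i\})$, which tends to $0$. This proves
\[
\Tr F(r^2\Delta)=r^{-2}k(0)\area+\tfrac13+\kappa+o(1).\qedhere
\]
\end{proof}

\begin{lemma}\label{growth}
There is an absolute $c>0$ such that for every $\eta>0$ there is an $\e>0$ with
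\[
R_{k_r}(\mu)\ge cE(r/2)-\eta E(100r)\qquad\text{for }\mu\in\M(\e,\delta),\ r\le r_0(\e,\delta).
\]
\end{lemma}

\begin{proof}
Below, $o(1)$ tends to zero with $\e$, uniformly for $r\le r_0(\e,\delta)$. Consider any fixed disc in the chart \eqref{chart}. There $u\ge-o(1)$. By \eqref{jensen}, the lengths of segments and the area of the disc exceed their Euclidean values by at most $o(1)$. Thus distances and area measure are within $o(1)$ of the Euclidean ones on each fixed disc. In particular $\{|z|<40\}\subset B(y,50)$.

By invariance, $Q(p,p')=q(|p|,|p'|,|p-p'|)$ for a continuous function $q$ with compact support. In Lemma \ref{local} we may replace the three arguments by the distances on the magnified surface, at a cost of $o(1)$. Now fix $p,p'$ and integrate over $y$, using the chart at $p$. By \eqref{psi},
\begin{equation}\label{J}
R_{k_r}(\mu)=\iint_{p\ne p'}J\big(d_\mu(p,p')/r\big)\,d\mu\,d\mu+o(1)E(100r).
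\end{equation}
Here $J$ is the corresponding integral of $q$ over the plane. It is continuous, supported in $[0,16]$, and independent of $\e$ and $\mu$.

To identify $J$, take a polyhedron $\mu_1$ with atoms smaller than $\e/2$, and take $r$ very small. Choose $w,w'$ far from the vertices, at mutual distance $sr$ with $s>0$. The remainder of $\mu_1+t\sigma_w+t'\sigma_{w'}$ vanishes when $tt'=0$, by Lemma \ref{add}. By \eqref{second}, it equals $t^2\dot N(s)+O(t^3)$ when $t=t'$. Compare this with \eqref{J}, and let first $t$ and then $\e$ tend to zero. We get $J=\dot N/2$, which is nonnegative, and positive on $[0,1/2]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{poly}]
Take $\eta=200^{-10C_0}c$ in Lemma \ref{growth}, and let $\e\le1/16$ be the resulting number. Put $\kappa_0=f(\e)$. Let $S$ be isospectral to $P$. By Lemma \ref{const}, $\kappa(S)=\kappa(P)$, so all atoms of both surfaces are smaller than $\e$. Up to scale, each therefore belongs to $\M(\e,\delta)$ for some $\delta$.

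By Lemma \ref{add}, the remainders of $P$ vanish for all profiles of small range. By Lemma \ref{const}, so do those of $S$. Lemma \ref{growth} gives $E(r/2)\le200^{-10C_0}E(100r)$ on $S$ for all small $r$. Hence $E(t)=O(t^{10C_0})$, and Corollary \ref{dicho} shows that $S$ is a polyhedron.
\end{proof}

\section{Links and triangles}

Let $I(S)$ be the set of congruence classes of convex surfaces isospectral to $S$, with the Gromov--Hausdorff metric. Suppose $S_n\to S$ and $L_n\in I(S_n)$. By (b), (c) and Lemma \ref{const}, the $L_n$ have bounded diameters and areas bounded away from zero. So a subsequence converges, and its limit belongs to $I(S)$. Thus $I$ is upper semicontinuous with compact values.

By Theorems \ref{klee} and \ref{fort}, a typical $K$ is of class $C^1$ and is a point of lower semicontinuity of $I$. \emph{Fix such a $K$, and fix $L\in I(K)$.} Every surface close enough to $K$ then has an isospectral partner as close to $L$ as we wish. Since $\kappa(L)=\kappa(K)=0$, neither surface has conical points. So all atoms of nearby surfaces are small, and $\kappa$ is small there too.

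On a polyhedron, a \emph{closed diffractive geodesic} is a closed geodesic or a closed chain of geodesic segments between vertices. We use the following trace formula. It has been applied to inverse problems before, for instance to trapezoids in \cite{HLR}.

\begin{theorem}[Hillairet \cite{H1,H2}; see also Ford and Wunsch \cite{FW}]\label{wave}
For $t>0$, the distribution $\Tr e^{-it\sqrt\Delta}$ is smooth away from the lengths of closed diffractive geodesics. Consider a chain with $j$ segments of lengths $l_i$, total length $l$ and primitive length $l_0$. Suppose it makes angles $\alpha_i$ at vertices of curvature $x_i$, and that no $\alpha_i$ equals $\pm\pi$ modulo the cone angle. Then it contributes $\int e^{-i(t-l)\xi}a(t,\xi)\,d\xi$, where $a$ is a symbol with leading term
\[
c_j\,l_0\,\xi^{-j/2}\prod_{i=1}^j D(x_i,\alpha_i)\,l_i^{-1/2}\qquad(\xi\to+\infty).
\]
Here $c_j\ne0$ depends only on $j$, and $D(x,\alpha)=D_x(\sqrt{-1}\,\alpha)$.
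\end{theorem}

For small $x>0$ and $0\le\alpha\le2\pi/3$ we have $D(x,\alpha)>0$.

Let $\ell(M)$ be the least distance between vertices of a polyhedron $M$. A \emph{link} is a shortest path between two vertices of length less than $1.85\,\ell(M)$. A \emph{triangle} is a cycle of three links with perimeter less than $3.7\,\ell(M)$.

\begin{lemma}\label{links}
Let $P$ and $M$ be isospectral polyhedra, sufficiently close to $K$ and $L$ respectively. Then their triangles bound flat Euclidean triangles, and $\ell(P)=\ell(M)=:\ell$. Moreover, the following sums agree for $P$ and $M$.
\begin{enumerate}
\item For each $s<1.85\,\ell$, the sum of $D(x_a,0)D(x_b,0)$ over the links $ab$ of length $s$.
\item For each $s<3.7\,\ell$ that is not twice the length of a link, the sum of $\prod D(x_i,\alpha_i)l_i^{-1/2}$ over the triangles of perimeter $s$.
\end{enumerate}
Links of length at most $1.1\,\ell$ meet only at common endpoints.
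\end{lemma}

\begin{proof}
Let polyhedra $M_n$ converge to $K$ or to $L$. Their largest atoms tend to $0$, so the number of vertices tends to infinity and $\ell(M_n)\to0$. Rescale so that $\ell=1$. Every pointed limit is complete and flat, and has quadratic area growth by (c). It is therefore the plane. The vertices stay $1$-separated, their angles tend to $2\pi$, and the convergence is smooth away from them. Geodesic segments of bounded length converge to straight segments. So it suffices to check the geometric assertions in the plane, with a margin.

In the plane there is no closed geodesic or geodesic loop. A closed chain of length at most $3.7$ with vertices in a $1$-separated set has two or three sides. A segment of length at most $1.85$ between two of the points stays more than $0.3$ away from all the others. On the polyhedron, a chain with two sides therefore runs back and forth along a unique link.

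A chain with three sides has sides at most $1.7$ and angles less than $117^\circ$. Each point inside it is within $1.7/\sqrt3<1$ of a corner, so it contains no other vertex. On the polyhedron it therefore bounds a flat triangle. Finally, a convex quadrilateral with sides at least $1$ has a diagonal of length at least $\sqrt2$. This excludes crossings of short links.

Thus Theorem \ref{wave} applies to all closed diffractive geodesics shorter than $3.7\,\ell$. Links give symbols of order $-1$, and triangles give symbols of order $-3/2$. Contributions of the same order and length cannot cancel, because $D>0$. The first positive singular time is $2\ell$, and the leading coefficients give the two sums.
\end{proof}

\begin{lemma}\label{angles}
Let $\mathcal V$ be a neighbourhood of $L$. Every polyhedron $P$ close enough to $K$ is isospectral to a polyhedron $M\in\mathcal V$ with the same list of vertex curvatures $x_1,\dots,x_n$.
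\end{lemma}

\begin{proof}
We may assume $\mathcal V$ small and closed. Choose rationally independent numbers $t_i\in[1,1.01]$ with $t_1=1$, and put $s_i=st_i$ for small $s>0$.

Around the $i$th vertex of $P$, take three symmetrically placed points at mutual distance $s_i$. Cut off the tip that they span, and glue in a flat equilateral triangle. This replaces the vertex by three vertices of curvature $x_i/3$. By (a) we obtain convex polyhedra $P_s$, and $P_s\to P$ as $s\to0$. For small $s$, the only links of $P_s$ are the sides of the new triangles.

By lower semicontinuity there is an $M_s\in I(P_s)\cap\mathcal V$. It is a polyhedron by Theorem \ref{poly}. By Lemma \ref{links}, its links have lengths among the $s_i$, and its triangles have perimeters among the $3s_i$. By rational independence, all its triangles are equilateral.

No two of these triangles share a vertex. Indeed, every distance between vertices is at most $1.01s$ or at least $1.85s$. So two links at a vertex form an angle that is either within $2^\circ$ of $60^\circ$ or larger than $130^\circ$. Two triangles with a common side give an angle of $120^\circ$. If they have only a vertex in common, the smaller gap between them is at most $120^\circ$, hence close to $60^\circ$. Adding the angle of one triangle again gives a forbidden angle.

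Put $g(m)=D(m/3,\pi/3)^3$. The function $D(x,\pi/3)/x$ is smooth and positive near $0$. So for small arguments $\log D(\cdot,\pi/3)$ is concave and $g(m)/m$ is strictly increasing. Let $m_{i1},m_{i2},\dots$ be the total curvatures at the corners of the triangles of side $s_i$ in $M_s$. Lemma \ref{links} and concavity give
\[
g(x_i)\le\sum_jg(m_{ij}).
\]
It follows that $\sum_jm_{ij}\ge x_i$, with equality only if there is exactly one such triangle. But the triangles have no common vertices, so $\sum_{i,j}m_{ij}\le2=\sum_i x_i$. Hence the whole curvature of $M_s$ sits on $n$ triangles, with masses $x_1,\dots,x_n$.

Let $s\to0$. A subsequence of the $M_s$ converges to some $M\in I(P)\cap\mathcal V$, with curvature $\sum x_i\delta_{q_i}$. Since $\kappa(M)=\kappa(P)$ and $f(x+x')>f(x)+f(x')$, the points $q_i$ are distinct.
\end{proof}

\section{Concluding steps}

Now that the curvatures are known, they can serve as labels for the vertices. We choose polyhedra whose links draw a fine map of $K$.

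\begin{lemma}\label{graph}
For every $\eta>0$ there are a polyhedron $P$ within distance $\eta$ of $K$, and a graph $\G$ on the set of all its vertices, with the following properties. Edge lengths are measured by $d_P$.
\begin{enumerate}
\item Every edge of $\G$ is shorter than $1.1\,\ell(P)$.
\item $\G$ is a subdivision of a $3$-connected planar graph, and its face cycles are shorter than $\eta$.
\item The vertices are $\eta$-dense in $P$, and the path metric of $\G$ satisfies $d_\G<d_P+\eta$ on them.
\item The products $D(x_a,0)D(x_b,0)$, $a<b$, are linearly independent over $\mathbb Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a smooth surface $K_0$ of positive curvature close to $K$, and a geodesic triangulation of $K_0$ with small mesh $\tau$. Add a shortest path between each two of its vertices. These paths cut the triangles into convex polygons. In each polygon, join an interior point to all nodes on its boundary. This gives a simplicial triangulation.

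Next, replace every vertex by a tiny geodesic circle, deleting the parts of edges inside the circle. By Steinitz's theorem, the resulting graph is that of a truncated simplicial polytope, so it is $3$-connected. Its arcs meet at angles $\pi/2$ or $\pi$, and its faces have perimeter $O(\tau)$. Every point of the graph is within graph distance $O(\tau)$ of the circle around an original vertex. So, if the circles are small enough, its path metric exceeds $d_{K_0}$ by $O(\tau)$.

Subdivide all arcs into pieces of length $(1+o(1))t$, with $t\to0$. Call the resulting graph $\G$. Its vertices have mutual distances at least $(1-o(1))t$. Let $P$ be the boundary of their convex hull. By strict convexity, they are exactly the vertices of $P$. As $K_0\to K$ and $\tau\to0$, we have $P\to K$. Since $K$ is $C^1$, the normals of both $K_0$ and $P$ converge uniformly to those of $K$. So the central projection from $K_0$ to $P$, which fixes the vertices, has bi-Lipschitz constant tending to $1$. This gives properties 1--3.

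By (d), these properties survive small changes of the curvatures $x_a$ with $\sum x_a=2$. For property 4, it therefore suffices to show that the products are linearly independent as analytic functions on the convex set $\{0<x_a<1/2,\ \sum x_a=2\}$. Now
\[
D(x,0)=-\frac{\cot(\pi/2\beta)}{2\pi\beta}
\]
has a simple pole at $x=1/2$. Let $x_a,x_b\to1/2$ while the other curvatures tend to $1/(n-2)$, where $n\ge5$ is the number of vertices. Only the product indexed by $a,b$ has a double pole. Its coefficient in any linear relation must therefore vanish.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $K$ and $L$ be as fixed in Section 5. Take $P$ and $\G$ from Lemma \ref{graph}, with $\eta\to0$. By Lemma \ref{angles}, there are polyhedra $M\to L$ such that $M$ is isospectral to $P$ and its vertices $q_a$ have the same curvatures as the vertices $p_a$ of $P$.

Apply the first part of Lemma \ref{links}. By property 4, $q_aq_b$ is a link of length $s$ if and only if $p_ap_b$ is. By property 1 and the last assertion of Lemma \ref{links}, the graph $\G$ is therefore embedded in $M$, with the same edge lengths. It contains all vertices of $M$.

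By Whitney's theorem \cite{Wh}, a $3$-connected planar graph has the same face cycles in every embedding in the sphere. So each face of $\G$ in $M$ is a flat disc of perimeter less than $\eta$. The developing map of such a disc is open, so its image lies in the convex hull of the developed boundary. Hence every straight segment in the face reaches the boundary within length $\eta$. It follows that the points $q_a$ are $2\eta$-dense in $M$. By property 3,
\[
d_M(q_a,q_b)\le d_\G(p_a,p_b)<d_P(p_a,p_b)+\eta .
\]

As $\eta\to0$, a subsequence of the maps $p_a\mapsto q_a$ converges to a $1$-Lipschitz map of $K$ onto $L$. The two areas are equal, by Lemma \ref{const}. By Li's theorem \cite{Li}, a $1$-Lipschitz surjection between compact Alexandrov spaces of the same dimension and volume is an isometry, provided that the domain has no boundary. So $K$ and $L$ are isometric. By Pogorelov's uniqueness theorem in (a), they are congruent.
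\end{proof}

\end{document}
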